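\documentclass[10pt,oneside]{amsart}
\usepackage[a4paper,text={140mm,220mm},centering]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\wt}{\widetilde}
\newcommand{\sm}{\smallsetminus}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Fix}{Fix}

\begin{document}

\title{Left-orderability and property R}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if surgery on a knot in a homology sphere $Y\neq S^3$ gives $S^1\times S^2$, then $\pi_1(Y)$ is left-orderable. If $Y$ is atoroidal, then it also carries a co-oriented taut foliation. This proves the L-space conjecture for the atoroidal boundaries of Mazur manifolds.
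\end{abstract}

\maketitle

\section{Introduction}

Gabai's property R theorem \cite{Gab87b} says that the unknot is the only knot in $S^3$ with a surgery to $S^1\times S^2$. Many other homology spheres contain a knot with such a surgery. They are the boundaries of the \emph{Mazur manifolds}, the contractible $4$-manifolds built from one handle of each index $0$, $1$ and $2$. Kirby and Melvin \cite{KM78} asked whether the knot is still unique. Kim and Park \cite{KP19}, and independently Hayden, Mark and Piccirillo \cite{HMP19}, showed that it is not. In this article, we show that property R extends to homology spheres in a different form. If $\pi_1(Y)$ is not left-orderable, then no non-trivial knot in $Y$ has a surgery to $S^1\times S^2$.

\begin{theorem}\label{thm:main}
Let $Y\neq S^3$ be a homology sphere that bounds a Mazur manifold. Then $\pi_1(Y)$ is left-orderable. If $Y$ contains no incompressible torus, then $Y$ carries a co-oriented taut foliation.
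\end{theorem}

The L-space conjecture \cite{BGW13,Juh15} predicts that three conditions on an irreducible rational homology sphere are equivalent: having a left-orderable fundamental group, carrying a co-oriented taut foliation, and not being an L-space. For $Y$ as above, the third condition is due to Conway and Tosun \cite{CT20}; see \cite{HL20,DLMS26} for more on the Floer homology of these manifolds. Theorem~\ref{thm:main} supplies the first condition in all cases and the second in the atoroidal case. It follows from the next theorem and work of Scharlemann \cite{Sch90} and of Boyer, Gordon and Hu \cite{BGH21}.

\begin{theorem}\label{thm:foliar}
Let $K$ be a hyperbolic knot in a homology sphere, and suppose that $0$-surgery on $K$ gives $S^1\times S^2$. Then every other Dehn filling of the exterior of $K$ carries a co-oriented taut foliation.
\end{theorem}

We do not construct foliations when the exterior of $K$ is toroidal. Earlier constructions of taut foliations on Dehn fillings include those for slopes near $0$ on knots in $S^3$ \cite{LR14}, and those for special classes of knots, such as composite knots \cite{DR21} and $(1,1)$-knots \cite{LN26}.

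The proof of Theorem~\ref{thm:foliar} has two steps. First, we use the fact that $K$ has trivial Alexander module to make its group act on the line so that the peripheral subgroup has a fixed point. Second, we consider laminations of the exterior whose leaves are arranged in levels along this line and whose complementary regions are taut. A Seifert surface spun around a boundary-parallel torus is one of them. We show that the levels can be raised as long as the torus leaf is present, and that they cannot be raised forever. The result is a lamination without torus leaves, and Gabai's filling theorem \cite{Gab87a} applies to its complement.

The action is built by the method of Burns and Hale \cite{BH72}, in the relative form of \cite{ADS18}. Level surfaces of an action on the line appear in \cite{Dun20,Li24}. The infinite isotopy in Proposition~\ref{prop:normal} is adapted from Brittenham \cite{Bri95} and Gabai \cite{Gab99}.

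\section{Proof of Theorem~\ref{thm:foliar}}

Let $X$ be the exterior of $K$, let $\wt X$ be its universal cover, and let $G=\pi_1(X)$. Fix a component of $\partial\wt X$, and let $C=\langle\mu,\lambda\rangle$ be its stabilizer, where $\lambda$ is the longitude. Let $\phi\colon G\to\Z$ be the abelianization, with $\phi(\mu)=1$, and let $G'$ be its kernel. Let $\Sigma$ be a Seifert surface of minimal genus $g\geq1$, and let $N$ be $X$ cut along $\Sigma$. We use the terminology of \cite{Gab83} for sutured manifolds.

The infinite cyclic cover $X_\infty$ is a union of copies $N_i=\mu^iN_0$ of $N$. Put $X_i=\bigcup_{j\leq i}N_j$. Since $0$-surgery on $K$ gives $S^1\times S^2$, we have $H_1(X_\infty)=H_2(X_\infty)=0$. By the Mayer--Vietoris sequence, the first Betti numbers of $X_0$ and its complement add up to $2g$. After replacing $\mu$ by $\mu^{-1}$ if necessary, we may assume that $H_1(X_0;\Q)\neq0$.

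\subsection{An action on the line}

\begin{proposition}\label{prop:action}
The group $G$ acts on $\R$ by orientation-preserving homeomorphisms, without a global fixed point, so that the following hold.
\begin{enumerate}
\item $C$ fixes a point $o$, and no finite index subgroup of $C$ fixes another point.
\item $\pi_1(N_0)$ fixes a point $l_0<o$. As $i$ increases, the points $l_i=\mu^il_0$ decrease from $o$ to $-\infty$.
\item Let $H\leq G$ be finitely generated with $\Fix(H)\neq\emptyset$, and let $I$ be a component of $\R\sm\Fix(H)$. Then there are an epimorphism $\alpha\colon H\to\Z$ and an increasing sequence $(x_n)_{n\in\Z}$ in $I$, tending to the two ends of $I$, such that $hx_n=x_{n+\alpha(h)}$ for all $h\in H$.
\end{enumerate}
\end{proposition}

\begin{proof}
The subgroups $\Gamma_i=\pi_1(X_i)$ contain $\lambda$, exhaust $G'$, and satisfy $\mu\Gamma_i\mu^{-1}=\Gamma_{i+1}$. Call $L\leq G'$ \emph{$i$-small} if it is generated by $\Gamma_i$ and a finite set, and $H_1(\Gamma_i;\Q)\to H_1(L;\Q)$ is onto. Two $i$-small subgroups generate an $i$-small subgroup, so the union $P_i$ of all of them is a subgroup. We have $P_i\leq P_{i+1}=\mu P_i\mu^{-1}$.

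We claim that $P_0\neq P_1$. Let $L$ be $0$-small. The corresponding cover of $X$ has the form $X_0\cup_\Sigma Z$, and $\pi_1(Z)$ is finitely generated. Let $Z_0$ be an irreducible compact core of $Z$ containing $\Sigma$ \cite{McC86}, and let $\Sigma'$ be the closure of $\partial Z_0\sm\Sigma$. One component of $\Sigma'$ maps to a singular Seifert surface in $X$, so it has genus at least $g$ \cite[Corollary~6.18]{Gab83}. Hence
\[
2\chi(Z_0,\Sigma)=\chi(\Sigma')-\chi(\Sigma)\leq0 .
\]
Since $L$ is $0$-small, $H_1(Z_0,\Sigma;\Q)=0$, and therefore $H_2(Z_0,\Sigma;\Q)=0$. So $H_1(\Gamma_0;\Q)$ injects into $H_1(L;\Q)$. It follows that $H_1(P_0;\Q)\neq0$. As $G'$ is perfect, $P_0\neq G'$, and the claim follows.

Let $F\subset P_1$ be a finite set which is not contained in $P_0$. Then some non-zero homomorphism $\langle P_0,F\rangle\to\Q$ vanishes on $P_0$, for otherwise $\langle L,F\rangle$ would be $0$-small for a large enough $0$-small $L$. Let $F_1$ be the intersection of $F_0=F$ with the kernel of such a homomorphism, and repeat. This gives sets $F_0\supset F_1\supset\dots\supset F_k=F\cap P_0$. Write $h\preceq_Fh'$ if every $F_j$ containing $h'$ contains $h$. By compactness, there is a total preorder $\preceq$ on $P_1$ which agrees with some $\preceq_F$ on each finite set.

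For $h\in P_1\sm P_0$, the sets $D=\{h'\prec h\}$ and $D'=\{h'\preceq h\}$ are subgroups containing $P_0$, the subgroup $D$ is normal in $D'$, and $D'/D$ is torsion-free abelian. Indeed, each instance of these statements involves finitely many elements, and it holds for $\preceq_F$. We refine this chain of subgroups using an ordered basis of each $(D'/D)\otimes\Q$, and we conjugate it by all powers of $\mu$. Put $P=\bigcap P_i$. We obtain a $\mu$-invariant chain in which each $h\in G'\sm P$ lies in $D'\sm D$ for consecutive members $D\lhd D'$, together with $\mu$-invariant embeddings $D'/D\leq\Q$. Declare $h$ to be positive if its image in $\Q$ is positive.

This defines a total order on $G'/P$ in which the cosets of all members of the chain are convex. It is invariant under left multiplication by $G'$ and conjugation by $\mu$, hence under $G$. No coset of a $P_i$ has a largest or a smallest element, so the order is dense and its completion is $\R$. The action has no global fixed point once (1) is proved, since $P\neq G'$. Let $o$ be the coset $P$. Each coset of $P_i$ spans a bounded open interval, which we call an \emph{$i$-interval}. An element $h\in G$ takes $i$-intervals to $(i+\phi(h))$-intervals.

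Suppose that $H$ fixes $x$ and $\phi(H)\neq0$. The point $x$ lies in an $i$-interval for all large $i$. Applying $H$, we see that it lies in an $i$-interval $I_i$ for every $i$, and that $hI_i=I_{i+\phi(h)}$. The closure of $I_i$ lies in $I_{i+1}$. The union of the $I_i$ is $\R$, and their intersection is $\{x\}$, since it contains at most one point of $G'/P$. The endpoints of the $I_i$ with $i\in\phi(H)$ give (3) for $H$. We also obtain (1), and (2) holds with $l_i$ the left endpoint of the $i$-interval containing $o$.

Finally, suppose that $H\leq G'$. After conjugating $H$, we may assume that $o\in I$. Since $H$ is finitely generated, there are consecutive members $D\lhd D'$ of the chain with $H\leq D'$ and $H\not\leq D$. The image of $H$ in $D'/D\leq\Q$ is infinite cyclic. This defines $\alpha$, and we take $x_n=\sup h^nD$, where $h\in H$ maps to the positive generator.
\end{proof}

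\subsection{Labelled branched surfaces}

A \emph{cut} is a symbol $x^-$ or $x^+$ with $x\in\R$, thought of as lying just below or just above $x$. In the order topology on cuts, closed bounded intervals are compact, and the cuts above a given real number form an open and closed set.

Let $B$ be a compact co-oriented branched surface in the interior of $X$. A \emph{region} is the closure of a component of $\wt X\sm\wt B$. A \emph{labelling} is an equivariant map $\ell$ from the set of regions to $\R$ which does not decrease when we cross $\wt B$ in the positive direction. The region containing the $C$-invariant boundary plane has label $o$. For a cut $y$, let $A_y$ be the union of the regions with label below $y$, let $E_y$ be the union of the other regions, and put
\[
L_y=A_y\cap E_y .
\]
The \emph{level surface} $L_y$ is a co-oriented surface carried by $\wt B$. Its intersection with any compact set is a locally constant function of $y$. Level surfaces may overlap in $\wt B$, and we picture them as pushed off each other in the order of their cuts.

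More precisely, delete the sectors across which $\ell$ is constant, and blow up each label in $\R$ to an interval. A sector between labels $a<b$ can be thickened by the part of the blown-up line between the intervals of $a$ and $b$. This foliates a fibred neighbourhood $N(B)$. Removing the interiors of the blown-up intervals leaves a lamination $\Lambda$ of $X$, whose leaves lift to the components of the $L_y$. It is not empty, since $G$ has no global fixed point. The components of the exterior of $N(B)$ are sutured manifolds, which we call \emph{holes}. The surfaces $R_-$ and $R_+$ of a hole face the lower and the higher labels, and $\partial X$ is a toral suture.

The group $G$ is locally indicable \cite{BRW05}. By \cite{JL20}, $\Z G$ embeds in a skew field $\D$ whose Betti numbers are the $\ell^2$-Betti numbers and which is \emph{Hughes-free}. That is, write $\D_H$ for the skew subfield generated by a subgroup $H$. If $H$ is finitely generated and $\alpha\colon H\to\Z$ is onto, then $\D_H$ is the field of fractions of a skew Laurent polynomial ring $\D_{\ker\alpha}[t^{\pm1}]$. We call a $\Z G$-chain complex \emph{acyclic} if its homology with coefficients in $\D$ vanishes.

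We say that $(B,\ell)$ is \emph{admissible} if
\begin{enumerate}
\item[(A1)] every component of every $L_y$ is a plane, and
\item[(A2)] the complex $\bigoplus_{x\in\R}C_*(A_{x^+},A_{x^-})$ is acyclic.
\end{enumerate}
By excision, (A2) says that $H_*(W,R_-;\D)=0$ for every hole $W$. It is related to tautness by the following theorem of Herrmann.

\begin{theorem}[\cite{Her23}]\label{thm:herrmann}
Let $W$ be a connected irreducible sutured manifold with infinite fundamental group and $\chi(R_-)=\chi(R_+)$. Suppose that $R_\pm$ and the sutures are incompressible. Then $W$ is taut if and only if the $\ell^2$-Betti numbers of $(W,R_-)$ vanish.
\end{theorem}

\begin{proposition}\label{prop:holes}
Let $(B,\ell)$ be admissible. After splitting $B$ along $\Lambda$, each complementary region of $\Lambda$ is either a product, or the union of one hole with product $I$-bundles over non-compact surfaces. Each hole $W$ is then taut, and $W$ and $R_\pm$ are $\pi_1$-injective in $X$.
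\end{proposition}

\begin{proof}
A closed complementary region $U$ of $\Lambda$ is the union of finitely many holes and a product $I$-bundle. Splitting adds compact parts of this bundle to the holes, which gives the first statement. By (A1), $U$ is irreducible, and $U$ and its boundary leaves are $\pi_1$-injective. Hence its hole $W$ is irreducible.

Suppose that an annular suture of $W$ is null-homotopic. Its boundary curves bound disks in the boundary leaves. These disks contain no non-compact surface, so they are components of $R_\pm$, and $W$ is a product ball. Otherwise, $W$ and $R_\pm$ are $\pi_1$-injective. By (A2), $\chi(W)=\chi(R_-)$, so $\chi(R_-)=\chi(R_+)$, and Theorem~\ref{thm:herrmann} applies.
\end{proof}

Two pairs satisfying (A1) are \emph{equivalent} if there are equivariant bijections between the planes of their level surfaces $L_y$ which preserve the side of a plane on which any other plane, or any component of $\partial\wt X$, lies. An equivalence identifies the components of the sets $A_y$ and $E_y$ and the inclusions among them. It preserves (A2). Indeed, the components of $A_{x^\pm}$ are contractible, so $C_*(A_{x^\pm})$ is a free resolution of $H_0(A_{x^\pm})$ over the stabilizer $G_x$. Thus (A2) says that the maps $H_0(A_{x^-})\to H_0(A_{x^+})$ induce isomorphisms on $\operatorname{Tor}^{\Z G_x}_*(\D,-)$.

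A torus leaf of an admissible pair is incompressible, so it is parallel to $\partial X$. By Proposition~\ref{prop:action}(1), its $C$-invariant lift lies in $L_{o^-}$ or $L_{o^+}$. We need to keep track of the direction in which the labels move away from such a leaf. Call an admissible pair \emph{low} if $A_{o^-}$ has a $C$-invariant component $Q$ with $Q\cap hQ\neq\emptyset$ for some $h\in G\sm C$. Call it \emph{high} if $E_{o^+}$ has such a component.

\begin{proposition}\label{prop:low}
Being low and being high are preserved by equivalence and by small changes of the labels. No admissible pair is both low and high. There is a low admissible pair.
\end{proposition}

\begin{proof}
The sets $Q$ and $hQ$ meet if and only if one contains the other, so equivalence preserves both properties. Each property is witnessed by paths in the interior of $Q$ from a point $z$ to $\mu z$, $\lambda z$ and $h^{-1}z$. This involves finitely many strict inequalities between labels and $o$, so it is an open condition.

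Suppose that $Q$ and $Q'$ witness the two properties. The plane of $\partial Q$ which separates them is $C$-invariant, so it covers a torus bounding a collar of $\partial X$. One of $Q$ and $Q'$ lies in the $C$-invariant lift of this collar. That lift is disjoint from its other translates, a contradiction.

For the last statement, let $B$ be the union of a boundary-parallel torus $T$, co-oriented towards $\partial X$, and the part of $\Sigma$ outside the collar that $T$ bounds. Label the $C$-invariant lift of the collar by $o$, and the adjacent lifts of $N$ by the points $l_i$. The order of the $l_i$ determines the co-orientation of $\Sigma$. A component of a level surface is either a lift of $T$, or a lift of $\Sigma$ with a half-plane attached to each boundary line. This gives (A1). The holes are the collar and the taut sutured manifold $N$, so (A2) holds by Theorem~\ref{thm:herrmann}. The pair is low, as we can take any $h\in\pi_1(N_0)\sm C$.
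\end{proof}

\subsection{Normal form}

Since $X$ is a hyperbolic knot exterior in a homology sphere, it has an ideal triangulation $\tau$ with a strict angle structure \cite{HRS12}. Normal triangles are then flat, and normal quadrilaterals are negatively curved. By the Gauss--Bonnet formula, there is $\epsilon>0$ such that
\begin{equation}\label{eq:GB}
\epsilon q\leq b-2\chi(F)
\end{equation}
for every compact surface $F$ assembled from normal disks as in a normal surface, with $q$ quadrilaterals and $b$ boundary edges. In particular, a closed normal surface with $\chi\geq0$ is a union of vertex links.

It also follows that a disk in a normal surface in $\wt X$ has size bounded in terms of its boundary length. Indeed, \eqref{eq:GB} bounds the number of quadrilaterals. The triangles then form surfaces with bounded total boundary length, each immersed in a Euclidean plane, so they have bounded area.

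From now on, level surfaces are transverse to $\wt\tau$. Fix an edge $e_0$ of $\wt\tau$, and let
\[
m(B,\ell)=\text{the smallest label of a region through which $e_0$ passes.}
\]
The labels at the two ends of $e_0$ are fixed translates of $o$. So $m$ is bounded above, and it does not decrease if we only remove points from the sets $L_y\cap e_0$.

A pair is \emph{clean} if its level surfaces meet the faces of $\wt\tau$ in arcs and the tetrahedra in disks. It is \emph{normal} if these disks are triangles and quadrilaterals. The points in which all the level surfaces meet an edge are ordered and signed, and a \emph{run} is a maximal set of consecutive points of the same sign. There are finitely many runs on an edge, and each $L_y$ meets a run at most once.

Given a clean pair, collapse each run to a point. Identify the arcs in a face that join the same runs, and then the disks in a tetrahedron that have the same boundary. The arcs and disks identified in this way are parallel and coherently co-oriented. As in \cite{FO84}, the result is a branched surface. Each of its regions is labelled by the number at which it enters $A_y$, and the level surfaces are unchanged up to normal isotopy. We call this the \emph{standard form} of the pair. If the number of runs is bounded, then only finitely many branched surfaces occur in standard forms.

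\begin{proposition}\label{prop:clean}
Every admissible pair is equivalent to a clean pair, obtained by deleting some components of the graphs $L_y\cap\wt\tau^{(2)}$ and capping off the others.
\end{proposition}

\begin{proof}
In each tetrahedron, equivariantly choose a ball whose boundary runs very close to the faces. The boundary spheres meet the level surfaces in curves, and each curve bounds a disk in its plane. These disks have uniformly bounded diameter. To see this, fix a tetrahedron. The cuts whose level surfaces meet it form a compact set, and the finitely many disks at one cut persist at all nearby cuts.

Therefore each plane $\Pi$ has a locally finite family of maximal disks. Their complement $\Pi^\circ$ is connected and unbounded, so it lies outside the balls and is a neighbourhood of one unbounded component of the graph. Replace each maximal disk by a disk in the corresponding ball, to obtain a plane $\Pi^*$. For any finitely many cuts, the new planes can be made disjoint. By the diameter bound, their intersections with a given tetrahedron are locally constant in $y$.

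The difference $\Pi-\Pi^*$ is a locally finite sum of compact cycles of bounded diameter. These cycles miss $\partial\wt X$ and the interior of $\Pi_1^\circ$ for every plane $\Pi_1$. The components of those sets are unbounded, so the cycles have winding number zero about them. Hence $\Pi_1^*$ lies on the same side of $\Pi^*$ as $\Pi_1$ does of $\Pi$, and likewise for the components of $\partial\wt X$. So the new planes bound nested sets, they are the level surfaces of a pair in standard form, and this pair is equivalent to the original one.
\end{proof}

Next we pass to limits. Labellings of a fixed branched surface converge if the label of each region does.

\begin{proposition}\label{prop:limit}
Let $\ell_n$ be admissible labellings of $B$ which converge to a labelling $\ell$ with normal level surfaces. Suppose that, for each $x$ which is not a label of $\ell$, each simple closed edge path in $L_{x^+}(\ell)$ bounds disks of bounded size in the surfaces $L_{x^+}(\ell_n)$ for large $n$. Then $(B,\ell)$ is admissible. The hypothesis on disks holds automatically if the pairs $(B,\ell_n)$ are normal.
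\end{proposition}

\begin{proof}
The last statement follows from the bound on normal disks. If $x$ is not a label of $\ell$, then $L_{x^+}(\ell)$ and $L_{x^+}(\ell_n)$ agree on any given compact set for large $n$. So every simple closed edge path in $L_{x^+}(\ell)$ bounds a disk in $L_{x^+}(\ell)$. Every cut is a limit of such cuts $x^+$, and by the bound on normal disks, the same is true for every level surface of $\ell$. There are no normal spheres, so (A1) holds.

To prove (A2), choose a cell structure on $X$ with $B$ as a subcomplex. Give each cell of $\wt X$ the smallest label of a region containing it. The complex in (A2) is the associated graded complex $\gr_\ell C_*(\wt X)$, in which only the incidences between cells with equal labels are kept. Let $u=\ell_n$ with $n$ large. Then every incidence which lowers $\ell$ also lowers $u$. So it suffices to prove the following claim.

\emph{Let $\cC$ be a finite based free $\Z G$-complex, with equivariant real functions $\ell$ and $u$ on its $\Z$-basis. Suppose that the differential preserves $\ell$ and does not increase $u$. If $\gr_u\cC$ is acyclic, then so is $\cC$.}

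We induct on the number of orbits of non-zero incidences. We may assume that $\cC$ is induced from a connected component $\cC_0$ of its incidence graph. The stabilizer $H$ of $\cC_0$ is finitely generated, and it fixes the value of $\ell$ on $\cC_0$. If $u$ is constant on $\cC_0$, there is nothing to prove.

Suppose first that the values of $u$ on $\cC_0$ do not lie in a single component of $\R\sm\Fix(H)$. Then the function $v=\operatorname{sign}(u-z)$ is non-constant for some $z\in\Fix(H)$. It defines a finite $H$-invariant filtration of $\cC_0$. The complex $\gr_v\cC_0$ has fewer incidences, so it is acyclic by induction. Hence so is $\cC_0$.

Otherwise, take $\alpha$ and $(x_n)$ from Proposition~\ref{prop:action}(3), and put $v=\max\{n: x_n\leq u\}$. This function is non-constant, so again $\gr_v\cC_0$ is acyclic. Choose a $\Z H$-basis on which $v=0$. In this basis, the total differential of $\cC_0$ is a matrix over $\D_{\ker\alpha}[t^{-1}]$, and its constant term is the differential of $\gr_v\cC_0$. The rank of such a matrix over $\D_H$ is at least the rank of its constant term. So $\cC_0$ is acyclic.
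\end{proof}

A normal admissible pair is \emph{reduced} if it is in standard form and has at most one torus leaf, and if such a leaf bounds a collar of $\partial X$ whose interior is a complementary region. Any normal admissible pair can be reduced, as follows. Its torus leaves are finitely many vertex links. Take the outermost complementary region that contains a boundary-parallel torus, and delete all the leaves between this torus and $\partial X$. This removes some holes and adds a collar to one. The remaining planes are unchanged, and the $\ell^2$-Betti numbers of a torus vanish, so the pair is still admissible. Reduction does not decrease $m$, and it does not make a pair high.

\begin{proposition}\label{prop:normal}
If $(B,\ell)$ is low, then there is a reduced pair $(B',\ell')$ which is not high and has $m(B',\ell')\geq m(B,\ell)$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:clean}, we may assume that $(B,\ell)$ is clean. Let $\Delta$ be a tetrahedron of $\tau$, and let $e$ be one of its six edges. The disks of $B$ in $\Delta$ have a dual tree, in which $e$ traces a path. By cancelling backtracks one at a time, we find an arc $e'$ in $\Delta$, parallel to $e$, which traces the reduced path. Isotope $B$ by pushing $e'$ onto $e$, and then apply Proposition~\ref{prop:clean}.

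This move produces an equivalent clean pair. It only removes intersection points with the edges, so it does not increase the number of runs. An arc in a face survives if both its endpoints do. Every disk of a level surface in a lift of $\Delta$ which met the lift of $e$ twice loses some of its vertices.

Repeat the move infinitely often, cycling through all choices of $(\Delta,e)$. Each $L_y$ meets an edge in finitely many points, so it eventually stabilizes in each tetrahedron of $\wt\tau$. A stable disk meets no edge twice, so it is a triangle or a quadrilateral. The number of runs stays bounded, and so do the labels in each tetrahedron. Hence a subsequence of the standard forms has the form $(B',\ell_n)$, with $\ell_n$ converging to a labelling $\ell'$.

If $x$ is not a label of $\ell'$, then $L_{x^+}(\ell')$ is the stable surface at the cut $x^+$. It follows that all level surfaces of $\ell'$ are normal. A simple closed edge path in $L_{x^+}(\ell')$ is present from some stage on. At each later stage it bounds a disk, and the number of vertices in this disk does not increase. So $(B',\ell')$ is admissible by Proposition~\ref{prop:limit}. The pairs $(B',\ell_n)$ are low, so $(B',\ell')$ is not high by Proposition~\ref{prop:low}. We finish by reducing it. None of these steps decreases $m$.
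\end{proof}

The next proposition is where tautness of the holes gives compactness.

\begin{proposition}\label{prop:finite}
Only finitely many branched surfaces occur in reduced pairs.
\end{proposition}

\begin{proof}
In this proof, all bounds depend only on $\tau$. The disks of $B$ cut the tetrahedra into pieces. Since $B$ is in standard form, adjacent parallel disks have opposite co-orientations. Call the piece between them a \emph{hill} if both point into it, and a \emph{valley} otherwise. There are at most six other pieces in each tetrahedron, and we call them \emph{special}. Hills and valleys alternate in each stack of parallel disks, so it suffices to bound the number of hills.

Take the middle disk of each hill, and glue these disks together wherever two hills meet along a face. This gives a compact surface $F$. Each boundary edge of $F$ lies on a special piece, so the number of boundary edges is bounded.

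Now compute the complex in (A2) using the cell structure given by $B$ and the truncated tetrahedra, with cells labelled as in the proof of Proposition~\ref{prop:limit}. The closed special pieces form a subcomplex with a bounded number of cells. By (A2), the homology of the quotient complex has bounded dimension over $\D$. The remaining $3$-cells, rectangles and edge segments of the hills span a direct summand of this quotient, because the cells on the top and bottom of a hill have smaller labels. They correspond to the cells of $F$ that are not in $\partial F$. Hence $|\chi(F)|$ is bounded. By \eqref{eq:GB}, so is the number of quadrilaterals in $F$.

It remains to count the triangles. The $j$th triangle of $B$ from an ideal vertex meets each of its edges in the $j$th run from that end. So two triangular hills that meet along a face have the same position $j$. A connected union of triangles of $F$ therefore contains at most one triangle from each corner of each tetrahedron. It cannot be closed, since it would then lie between two torus leaves. So each maximal such union is adjacent to a quadrilateral or to $\partial F$, and there are boundedly many of them.
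\end{proof}

\subsection{Removing the torus leaf}

\begin{proposition}\label{prop:raise}
Let $(B,\ell)$ be a reduced pair which is not high and has a torus leaf $T$. Then the $C$-invariant lift of $T$ lies in $L_{o^-}$, and there is a low pair $(B',\ell')$ with $m(B',\ell')>m(B,\ell)$.
\end{proposition}

\begin{proof}
The outer side of the lift of $T$ bounds a $C$-invariant component $Q$ of $A_{o^-}$ or of $E_{o^+}$. If $Q$ were disjoint from $hQ$ for all $h\notin C$, then $Q/C$ would be a compact submanifold of $X$ bounded by torus leaves. It would be the complement of the collar, and we would have $G=C$. So $Q$ witnesses that the pair is low or high. Hence the pair is low, and the lift of $T$ lies in $L_{o^-}$.

The lifts of the collar meet $e_0$ only at its two ends, and the adjacent regions have smaller labels. So $m$ will increase if we raise the labels of all the holes other than the collar.

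Split $B$ as in Proposition~\ref{prop:holes}. Let $W$ be a hole other than the collar. Choose a lift $\wt W$, with stabilizer $H=\pi_1(W)$ and label $x$. If $\Fix(H)$ accumulates at $x$ from above, we relabel $\wt W$ by a slightly larger fixed point. Otherwise, $x$ is the left endpoint of a component of $\R\sm\Fix(H)$. Let $\alpha$ and $(x_n)$ be given by Proposition~\ref{prop:action}(3). By \cite[Lemma~0.7]{Gab87a}, there is a surface $S$ dual to $\alpha$ which decomposes $W$ into a taut sutured manifold $W'$. Add $S$ to $B$, branching according to its co-orientation, so that $W$ is replaced by the components of $W'$. On the new regions in $\wt W$ there is an integer-valued function $v$ which increases by one across $\wt S$, and we label them by $x_{v-k}$ for a large integer $k$.

Doing this equivariantly for every $W$ gives a pair $(B',\ell')$. We take both branched surfaces to be generic. We take the new labels so close to the old ones that the paths witnessing lowness still do so, and that the following holds.
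\begin{equation}\label{eq:small}
\begin{minipage}{0.84\textwidth}
If a new region inside an old region $Z$ meets an old region $Z'$ with $\ell(Z)<\ell(Z')$, then its label is less than $\ell(Z')$.
\end{minipage}
\end{equation}
These are finitely many conditions modulo $G$, and \eqref{eq:small} shows that $\ell'$ is a labelling. The new holes are taut and $\pi_1$-injective, so (A2) holds by Theorem~\ref{thm:herrmann}. It remains to check (A1).

Call a pair of spaces \emph{thin} if its integral homology vanishes in degrees at least $2$. An increasing union of thin extensions is thin. Every old or new region is thin relative to its $R_-$ and relative to its $R_+$, because the region and the components of these surfaces are contractible.

Fix a cut $y$, and use primes for the sets defined by $\ell'$. For an old region $Z\subset A_y$, let $Z^+$ be the union of the new regions in $Z$ with label above $y$, and let $Z^-$ be the union of the others. Either one of these is empty, or $Z^+=\{v\geq n\}$ for some $n$. By \eqref{eq:small}, $Z^+$ meets no old region with label between $\ell(Z)$ and $y$. In particular, the sets $Z^+$ are disjoint.

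The set $A_y$ is obtained from $A'_y$ by attaching each $Z^+$, either all at once or in order of increasing $v$. Each region is attached along its $R_-$. So $(A_y,A_y')$ is thin, and $H_j(A'_y)=0$ for $j\geq1$.

Any cycle in $E_y'$ lies in a finite union $E_y\cup Z_1^+\cup\dots\cup Z_r^+$. For cuts $w\leq y$, put $F_w=E_w\cup Z_1^+\cup\dots\cup Z_r^+$, and let $w$ decrease from $y$. Across an interval of cuts containing no $\ell(Z_i)$, the extension is thin, by excision and (A1) for $\ell$. Across $\ell(Z_i)$, we attach whole old regions and sets $Z^-$, the latter in order of decreasing $v$. Each region is attached along its $R_+$, so this extension is thin as well. After finitely many steps, $F_w=E_w$, whose components are contractible. Hence $H_j(F_y)=0$, and so $H_j(E'_y)=0$, for $j\geq1$.

By the Mayer--Vietoris sequence, $H_1(L'_y)=H_2(L_y')=0$. So $L_y'$ is a union of planes.
\end{proof}

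\begin{proposition}\label{prop:notorus}
There is an admissible pair without torus leaves.
\end{proposition}

\begin{proof}
Suppose not. By Propositions~\ref{prop:low} and~\ref{prop:normal}, there are reduced pairs which are not high. Choose a sequence of them along which $m$ tends to its supremum over all such pairs. By Proposition~\ref{prop:finite}, we may assume that it has the form $(B,\ell_n)$ and that each label converges in $[-\infty,\infty]$.

We claim that the limits are finite. Let $X_\pm$ be the union of the holes whose labels tend to $\pm\infty$. It misses $\partial X$, and its boundary $F_\pm$ is a closed normal surface. Adding the equations $\chi(W,R_-)=0$ over its holes gives $\chi(X_+,F_+)=0$ and $\chi(X_-)=0$. Since $\chi(F_\pm)=2\chi(X_\pm)$, we get $\chi(F_\pm)=0$. So $F_\pm$ is a union of vertex links. If $F_-\neq\emptyset$, then $X_-$ meets every edge, and $m(B,\ell_n)\to-\infty$. If $F_+\neq\emptyset$, then $E_{o^+}(\ell_n)$ has a $C$-invariant component for large $n$. The plane of $L_{o^+}(\ell_n)$ which bounds it on the side of the $C$-invariant boundary plane covers a torus leaf, contrary to Proposition~\ref{prop:raise}. This proves the claim.

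The limit is admissible by Proposition~\ref{prop:limit}, and it is not high by Proposition~\ref{prop:low}. Its reduction attains the supremum of $m$. But Propositions~\ref{prop:raise} and~\ref{prop:normal} turn it into a reduced pair which is not high and has larger $m$, a contradiction.
\end{proof}

To foliate the holes, we use two theorems of Gabai. The first is \cite[Section~5]{Gab83}. The second is \cite[Theorem~1.8]{Gab87a}, applied to the double along $R_-\cup R_+$.

\begin{theorem}[\cite{Gab83,Gab87a}]\label{thm:gabai}
Let $W$ be a connected taut sutured manifold with $R_\pm\neq\emptyset$.
\begin{enumerate}
\item $W$ has a co-oriented Reebless foliation which is tangent to $R_\pm$ and meets the sutures in suspension foliations.
\item Suppose that $T$ is a toral suture and that every incompressible torus in $W$ is parallel to $T$. Then all but at most one of the Dehn fillings of $W$ along $T$ have such a foliation, transverse to the core of the filling.
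\end{enumerate}
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:foliar}]
Let $\Lambda$ be the lamination given by Proposition~\ref{prop:notorus}, with holes as in Proposition~\ref{prop:holes}. Let $W_0$ be the hole containing $\partial X$. Every hole has $R_\pm\neq\emptyset$, since $\chi(R_-)=\chi(R_+)$ and there are no torus leaves.

An incompressible torus in a hole is incompressible in $X$, so it bounds a collar of $\partial X$. The $C$-invariant lift of this collar misses $L_{o^-}$ and $L_{o^+}$, since its intersection with them would cover a union of torus leaves. So the collar misses $\Lambda$. Thus the torus lies in $W_0$ and is parallel to $\partial X$ there.

Let $r$ be any slope other than the possible exception in Theorem~\ref{thm:gabai}(2) for $W_0$. Foliate the filled hole $W_0(r)$ and the other holes by Theorem~\ref{thm:gabai}. These foliations extend over the remaining $I$-bundles, because a foliated $I$-bundle over a connected non-compact surface can have any holonomy on its boundary circles. We obtain a co-oriented foliation of the filling $X(r)$ that contains $\Lambda$.

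This foliation is taut. By \cite{Goo75}, a leaf that meets no closed transversal is a torus. It would lie in a hole and miss the core of the filling, and it would be incompressible in its foliated hole by Novikov's theorem \cite{Nov65}. But we have seen that such a torus is parallel to $\partial X$ in $W_0$, so it compresses in $W_0(r)$.

The only co-oriented taut foliation of $S^1\times S^2$ is the one by spheres \cite{Nov65}, and the leaves of $\Lambda$ are not spheres. So the exceptional slope is the longitude, and every other filling carries a co-oriented taut foliation.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

We first show that an essential torus in the knot exterior survives in the homology sphere. We use the following part of a theorem of Scharlemann.

\begin{theorem}[{\cite[Theorem~6.1]{Sch90}}]\label{thm:sch}
Let $J$ be a knot in a compact orientable $3$-manifold $V$ whose boundary is a compressible torus, and suppose that the exterior of $J$ is irreducible and has incompressible boundary. If $V'$ is obtained by a non-trivial surgery on $J$, then one of the following holds.
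\begin{enumerate}
\item $V$ is a solid torus, and $J$ is a $0$- or $1$-bridge braid in it.
\item $V'$ has a non-trivial lens space summand.
\item $V'$ is irreducible and has incompressible boundary.
\end{enumerate}
\end{theorem}

\begin{proposition}\label{prop:cases}
Let $K$ be a knot in a homology sphere $Y\neq S^3$ whose $0$-surgery is $S^1\times S^2$. Then either $K$ is hyperbolic, or $Y$ is irreducible and contains an incompressible torus.
\end{proposition}

\begin{proof}
A sphere in the exterior $X$ bounds a homology ball in $X$. This lies in $S^1\times S^2$, so it is a ball, and $X$ is irreducible. Since $Y\neq S^3$, the manifold $X$ is not a solid torus. It is not Seifert fibered either, for it would then fiber over the circle with fiber of positive genus, whereas $H_1(X_\infty)=0$. By Thurston's hyperbolization theorem, either $X$ is hyperbolic or it contains an essential torus.

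Such a torus cuts $X$ into two pieces $U$ and $U'$, where $\partial X\subset U$. It compresses in $S^1\times S^2$ but not in $U'$, so it compresses in the filling $V=U(\lambda)$. Apply Theorem~\ref{thm:sch} to the core $J$ of this filling, with $V'=U(\mu)$. Case (2) does not occur, because $V'$ lies in a homology sphere. In case (1), the braid $J$ has one strand, since it generates $H_1(S^1\times S^2)$. The torus would then be parallel to $\partial X$. So case (3) holds, and $Y=V'\cup U'$ is irreducible and toroidal.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $K\subset Y$ be the belt circle of the $2$-handle of the Mazur manifold. Its $0$-surgery is $S^1\times S^2$. If $K$ is hyperbolic, then $Y$ carries a co-oriented taut foliation by Theorem~\ref{thm:foliar}. The Euler class of this foliation vanishes, since $H^2(Y)=0$. A rational homology sphere with such a foliation has left-orderable fundamental group \cite{CD03,BH19}.

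If $K$ is not hyperbolic, then $Y$ is irreducible and toroidal by Proposition~\ref{prop:cases}. Boyer, Gordon and Hu \cite{BGH21} proved that every irreducible toroidal homology sphere has left-orderable fundamental group. This completes the proof.
\end{proof}

\end{document}
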